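\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\newtheorem{ipr}[ithm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mr}{\mathrm}
\newcommand{\CH}{\widetilde{\mr{CH}}}
\newcommand{\GW}{\mr{GW}}
\newcommand{\Lag}{\mr{Lag}}
\newcommand{\Th}{\mr{Th}}
\newcommand{\Tot}{\mr{Tot}}
\newcommand{\PT}{\mr{PT}}
\newcommand{\DT}{\mr{DT}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sq}{\operatorname{sq}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\RHom}{\operatorname{RHom}}

\title{Wall-Crossing Formula\\ for Quadratic Donaldson--Thomas Invariants}
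\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a wall-crossing formula for virtual fundamental classes in Chow--Witt groups, over any field $k$ of characteristic zero and with nothing inverted. For every smooth projective Calabi--Yau threefold we deduce the quadratic DT/PT correspondence. We also show that the quadratic stable pair series is a rational function, invariant under $q\mapsto\langle-1\rangle q^{-1}$. These identities hold in a twisted Chow--Witt group of the Chow variety. They give identities in $\GW(k)$, torsion included, whenever the second Chern class is even, for instance on every smooth quintic threefold.
\end{abstract}

\tableofcontents

\section*{Introduction}

Curves of degree $d$ and holomorphic Euler characteristic $n$ on a Calabi--Yau threefold $X$ can be counted with the Hilbert scheme $I_{d,n}$ or with the space of stable pairs $P_{d,n}$. Two statements govern these counts. The Donaldson--Thomas series is the product of its degree zero part with the stable pair series. In each degree, the stable pair series is a rational function invariant under $q\mapsto q^{-1}$. These were conjectured in \cite{MNOP,PT}. They were proved by Toda for unweighted Euler characteristics \cite{To1,To2} and by Bridgeland for the virtual counts \cite{Br}, using Behrend's theorem \cite{Be} and Hall algebras \cite{JS}.

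Levine's virtual classes \cite{LeCone} refine such counts to quadratic forms over the ground field. The main tool for studying them has been virtual localisation for the normaliser $N$ of the torus in $SL_2$, due to Levine for Witt cohomology \cite{LeLoc} and to D'Angelo for all $SL_\eta$-oriented theories \cite{DA}. It gives, for example, the degree zero series of $(\mb P^1)^3$ in $W(k)\otimes\mb Q$ \cite{LV}. However, a Calabi--Yau threefold has no vector fields to localise with. Moreover, the formula inverts an integer, in general even, which destroys the torsion of $W(k)$. Motivic Hall algebra identities such as that of \cite{Ch} have the second defect too. They require inverting $[\mb G_m]$, whose quadratic Euler characteristic has rank $0$ and Witt class $-2$.

In this paper we prove both statements for the quadratic invariants, in all degrees and all genera. The first step is to orient all the moduli spaces in a compatible way.

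\begin{ipr}[Propositions \ref{wu} and \ref{theta}]
The moduli spaces $I_{d,n}$ and $P_{d,n}$ are naturally oriented relative to the self-incidence line bundle $\mc I$ of the Chow variety $C_d$. If $c_2(X)\in 2\,\mr{CH}^2(X)$, then $\mc I$ is a square.
\end{ipr}

The virtual classes therefore push forward to elements $[I_{d,n}]$ and $[P_{d,n}]$ of $\CH_0(C_d,\mc I)$. For $d=0$ this group is $\GW(k)$. Put
\[ \DT_d(q)=\sum_n[I_{d,n}]\,q^n,\qquad \PT_d(q)=\sum_n[P_{d,n}]\,q^n. \]

\begin{ithm}[Theorem \ref{dtpt}]
Let $X$ be a smooth projective Calabi--Yau threefold over a field of characteristic zero. Then for every $d$ we have
\[ \DT_d(q)=\DT_0(q)\cdot\PT_d(q). \]
\end{ithm}

\begin{ithm}[Theorem \ref{rational}]
In the same situation, $\PT_d(q)$ is the expansion of a rational function whose denominator is a product of polynomials $1-q^{2e}$ with $1\le e\le d$. It satisfies
\[ \PT_d\big(\langle-1\rangle q^{-1}\big)=\PT_d(q). \]
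\end{ithm}

Taking ranks gives back the classical theorems. A square root of $\mc I$ turns the two theorems into identities in $\GW(k)$ (Corollary \ref{witt}). The factor $\langle-1\rangle$ cannot be omitted (Example \ref{line}). We do not prove a quadratic Gopakumar--Vafa multiple cover formula, which would be a stronger statement.

Both theorems come from a general wall-crossing formula without denominators, Theorem \ref{wcf}. We lift virtual classes to Lagrangian Chow--Witt cycles. Unlike zero-cycle classes, these form a Nisnevich sheaf, so the formula can be checked on a smooth local model. This model is a twisted form of a framed quiver. After enlarging the framing until the quiver is symmetric, the two sides of the wall become small resolutions of one variety. We compare them by constructing an isometry.

Several ingredients are quadratic versions of known ones. The Lagrangian cone is Behrend's \cite{Be}, and the specialisation of Lagrangian cycles goes back to Ginzburg and Sabbah \cite{Gi}. The local geometry of the walls over $\mb C$ is due to Toda \cite{To4}, and our auxiliary spaces are those of Joyce--Song \cite{JS}. For smallness in the symmetric case see \cite{MR}; symmetrising a framing is a familiar device in the theory of stable envelopes. Orientations over $\mb C$ were constructed in \cite{NO,JU}, and their relation to the Chow variety appears in \cite{MT}. Our use of Steenrod squares follows the idea of \cite{NO}. In degree zero, orientations over $k$ are due to Levine (see \cite{LV}).

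\section*{Notations and Conventions}

\begin{enumerate}
\item The field $k$ has characteristic zero. A \emph{space} is a separated algebraic space of finite type over $k$. Stacks are of finite type with affine diagonal. Points take values in field extensions of $k$.
\item We put $\delta=\langle-1\rangle$ and $\epsilon=-\delta$ in $\GW(k)$.
\item We write $\mb E$ for the motivic ring spectrum of Milnor--Witt $K$-theory, and we use the bivariant formalism of \cite{DJK}. For a space $a:M\to\operatorname{Spec}k$ with a line bundle $\mc I$, put $\omega_M(\mc I)=a^!\mb E\otimes\Th(\mc I-\mc O)$. The associated Borel--Moore groups are computed by Rost--Schmid complexes. Chow--Witt groups $\CH_r(M,\mc I)$ are indexed by dimension. Twists which differ by a square are identified.
\item A \emph{square class} in a line over a field $K$ is a non-zero vector up to $K^{\times2}$.
\item If $x$ is a critical point of a function $f$, then $\disc_xf\in k(x)^\times/k(x)^{\times2}$ is the determinant of the non-degenerate part of the Hessian $(\partial_i\partial_jf)(x)$.
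\item A \emph{Calabi--Yau threefold} is a smooth, projective, geometrically connected threefold $X$ with $H^1(X,\mc O_X)=0$, a fixed trivialisation of $K_X$, and a fixed polarisation $\mc O_X(1)$.
\end{enumerate}

\section{Preliminaries}

\subsection{Lagrangian Cycles}

Let $M$ be a space and $Z\subseteq M$ an integral closed subspace. Nisnevich locally there is a surjection $V\to\Omega_M$ from a vector bundle. Let $\Lambda_Z(V)\subseteq V$ be the closure of $\ker(V|_{Z^{sm}}\to\Omega_{Z^{sm}})$. It has dimension $\rk V$, and it is compatible with pullback along surjections $V'\to V$ over $\Omega_M$. Comparing the various such surjections shows that $\Lambda_Z(V)$ is the preimage of a set $\Lambda_Z$ of covectors $\xi\in\Omega_M\otimes k(x)$ which does not depend on $V$. A \emph{support} is a finite union of sets $\Lambda_Z$. For smooth $M$, the supports are the conic Lagrangian subvarieties of $T^*M$.

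\begin{defn}
Let $\underline\Omega$ be the presheaf $T\mapsto\Gamma(T,\Omega_M|_T)$ on smooth $M$-spaces. For a support $\Lambda$, let $\underline\Omega^\circ$ be the subpresheaf of sections with no value in $\Lambda$, and put $\Th_\Lambda=\underline\Omega/\underline\Omega^\circ$. The group of \emph{Lagrangian cycles} is
\[ \Lag(M,\mc I)=\operatorname*{colim}_\Lambda\ \big[\Sigma^\infty\Th_\Lambda,\ \omega_M(\mc I)\big]_{\mr{SH}(M)}. \]
The zero section gives a map $0^*:\Lag(M,\mc I)\to\CH_0(M,\mc I)$.
\end{defn}

\begin{lemma}\label{lag}
\begin{enumerate}
\item If $V\to\Omega_M$ is a surjection and $r=\rk V$, then
\[ \Lag(M,\mc I)=\operatorname*{colim}_\Lambda\CH_r(\Lambda(V),\mc I\otimes\det V). \]
In particular, a Lagrangian cycle is determined by its multiplicities at the generic points of $\Lambda(V)$.
\item $\Lag(-,\mc I)$ is a sheaf on the small Nisnevich site of $M$.
\item Lagrangian cycles have proper pushforwards and external products. These commute with each other, with \'etale pullback, and with $0^*$.
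\end{enumerate}
\end{lemma}

\begin{proof}
The map $V\to\underline\Omega$ is a Nisnevich torsor under its kernel, which is $\mb A^1$-contractible by scaling. Hence $V/(V\setminus\Lambda(V))\to\Th_\Lambda$ is a motivic equivalence. Since $V\to M$ is smooth, purity and localisation give the formula in (1). As $\dim\Lambda(V)=r$, the Rost--Schmid complex has no terms above dimension $r$. This gives the rest of (1).

It also shows that the mapping spectrum from $\Th_\Lambda$ to $\omega_M(\mc I)$ has no positive homotopy groups locally, and hence globally by descent. So its $\pi_0$ is a sheaf. A support on an \'etale $M$-space is contained in the pullback of a support on $M$, and (2) follows.

Let $\pi:M'\to M$ be proper and let $\Lambda'$ be a support on $M'$. Locally, extend $\pi$ to a map $A'\to A$ of smooth varieties. The Liouville forms of $T^*A$ and $T^*A'$ agree on $A'\times_AT^*A$, and the second one vanishes on every subvariety of $\Lambda'$. So the covectors $\xi$ with $\pi^*\xi\in\Lambda'$ at some point form a conic isotropic set, which lies in a support $\Lambda$. Pullback of forms then gives $\pi^*\Th_\Lambda\to\Th_{\Lambda'}$, compatibly with the zero sections. Together with the trace $\pi_*\omega_{M'}\to\omega_M$, this defines the pushforward.

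Products come from $\Th_\Lambda\boxtimes\Th_{\Lambda'}\simeq\Th_{\Lambda\times\Lambda'}$, which is checked locally as above. The compatibilities are those of the trace.
\end{proof}

For smooth $A$ of dimension $n$ we may take $V=\Omega_A$. Then $\Lag(A)$ is a subgroup of
\[ \mc Z(T^*A)=\operatorname*{colim}_{\dim\Sigma\le n}H^n_\Sigma\big(T^*A,\mathbf K^{MW}_n(K_A)\big). \]
For closed $M\subseteq A$, the group $\Lag(M)$ is the subgroup of $\Lag(A)$ of cycles lying over $M$. If $\pi:Y\to A$ is a proper map of smooth varieties, $\pi_*$ is given by the correspondence $T^*Y\leftarrow Y\times_AT^*A\to T^*A$. We write $\ell(Y)\in\Lag(Y)$ for the Thom class of the zero section, so that $0^*\ell(Y)=e(\Omega_Y)$.

\subsection{Specialisation}

Let $i$ and $j$ be the inclusions of $0$ and $\mb G_m$ in $\mb A^1$, and let $p$ be the structure map of $\mb A^1$. The transformation $p_*\to i^*$ is invertible on $\mb E$ and on objects supported at $0$, and hence on $j_*\mb E$. Evaluation at $1\in\mb G_m$ thus gives a map $i^*j_*\mb E\simeq p_*j_*\mb E\to\mb E$, that is, a map of $\mb E$-algebras
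\[ \mr{sp}:j_*\mb E\longrightarrow i_*\mb E\quad\text{in }\mr{SH}(\mb A^1). \]
On cohomology with supports of smooth $\mb A^1$-schemes, $\mr{sp}$ therefore commutes with pullbacks, proper pushforwards and products. It sends $\langle t\rangle$ to $1$, and it is restriction to $t=0$ on classes which extend over $\mb A^1$.

\begin{construction}\label{phi}
Let $f$ be a function on a smooth variety $A$. Define $\tau:T^*A\times\mb G_m\to T^*A$ by $\tau(\xi,t)=\xi+df/t$, and put
\[ \Phi_f=\mr{sp}\circ\tau^*:\mc Z(T^*A)\longrightarrow\mc Z(T^*A). \]
This map is $\GW(k)$-linear, commutes with \'etale pullback, and satisfies $\Phi_{f\boxplus g}(\alpha\times\beta)=\Phi_f\alpha\times\Phi_g\beta$.

The cycle $\Phi_f\ell(A)$ is supported on the normal cone of $\mr{Crit}(f)$, which is a conic Lagrangian \cite[\S4]{Be}. So it lies in $\Lag(\mr{Crit}f)$. Its image under $0^*$ is the localised Euler class $e(\Omega_A,df)$. If $Y$ is smooth and $\pi:Y\to A$ is proper, translation by $df/t$ commutes with the correspondence defining $\pi_*$. Hence
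\begin{equation}\label{phipush}
\Phi_f\,\pi_*\ell(Y)=\pi_*\,\Phi_{f\circ\pi}\ell(Y).
\end{equation}
\end{construction}

\section{Lagrangian Cycles of Smooth Varieties}

\subsection{Additivity}

\begin{pr}\label{cc}
For a variety $A$ there is a homomorphism $\mr{cc}:K_0(\mr{Var}/A)\to\Lag(A)$ such that
\[ \mr{cc}[Y]=(-1)^{\dim Y}\pi_*\ell(Y) \]
for $Y$ smooth and $\pi:Y\to A$ proper. It satisfies $\mr{cc}(\mb L\cdot x)=\delta\,\mr{cc}(x)$, where $\mb L=[\mb A^1]$.
\end{pr}

\begin{proof}
By \cite[Theorem 5.1]{Bi}, such $Y$ generate $K_0(\mr{Var}/A)$, subject to the blow-up relations $[\mr{Bl}_ZY]-[E]=[Y]-[Z]$. It is enough to check this relation in $\Lag(Y)$, where it is Zariski local.

Locally $(Y,Z)$ is \'etale over $(\mb A^c\times\mb A^m,0\times\mb A^m)$. By Lemma \ref{lag}(3) we are reduced to the blow-up of a rational point of $\mb P^c$. The difference of the two sides vanishes away from that point. So it lies in $\Lag(\operatorname{Spec}k)=\GW(k)$, and it equals its own degree.

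For smooth projective $Y$, the Gauss--Bonnet theorem \cite{LeAsp} gives $\deg e(\Omega_Y)=(-1)^{\dim Y}\chi(Y)$, where $\chi$ is the quadratic Euler characteristic. Since $\chi$ satisfies the blow-up relation, the difference is zero. The last claim follows from $\chi(\mb P^1)=1+\delta$.
\end{proof}

\subsection{Small Resolutions}

\begin{pr}\label{small}
Let $Y_+,Y_-$ be smooth of pure dimension $n$, with projective maps $\pi_\pm:Y_\pm\to B$ to a variety. Suppose that both maps are isomorphisms over an open set $B^\circ$. Suppose also that $Y_+\times_BY_+$ and $Y_-\times_BY_-$ have dimension less than $n$ over $B\setminus B^\circ$. Then
\[ \pi_{+*}\ell(Y_+)=\pi_{-*}\ell(Y_-)\quad\text{in }\Lag(B). \]
\end{pr}

\begin{proof}
The claim is local, so we may embed $B$ in an affine space $A$. Let $\Sigma\subseteq T^*A$ be a support carrying both cycles, and let $\eta=(a,\xi)$ be a generic point of $\Sigma$. Extend scalars to $k(\eta)$ and regard $\eta$ as a rational point. Since $\Sigma$ is Lagrangian, there is a quadratic polynomial $w$ on $A$ such that the graph of $dw$ meets $\Sigma$ transversally at $\eta$. Up to a common rank one factor, the multiplicities of our two cycles at $\eta$ are the components at $a$ of
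\[ (dw)^*\pi_{\pm*}\ell(Y_\pm)=\pi_{\pm*}\,e(\Omega_{Y_\pm},dw). \]

For a smooth variety $Y$ over $A$, put $\mc K_Y=(\Omega_Y^\bullet,dw\wedge)$. The components above are the classes of the finite dimensional graded spaces
\[ H_\pm=\mb H^*(Y_\pm,\mc K_{Y_\pm})_a \]
with their Grothendieck--Serre pairings. Indeed, the Koszul complex is the image of the Euler class in Hermitian $K$-theory. The Chow--Witt and coherent pushforwards agree on zero-cycles, because they agree on closed points (see \cite{BW}). So it is enough to find a graded isometry $H_+\simeq H_-$.

Let $\Gamma\subseteq Y_+\times_BY_-$ be the closure of the diagonal of $B^\circ$. Choose a projective resolution $\widetilde\Gamma\to\Gamma$, with projections $p_\pm$ to $Y_\pm$. Pullback of forms gives maps $p_\pm^*:\mc K_{Y_\pm}\to Rp_{\pm*}\mc K_{\widetilde\Gamma}$, and we write $p_{\pm*}$ for their Grothendieck duals. Then $\phi=p_{-*}p_+^*$ has adjoint $\phi^t=p_{+*}p_-^*$.

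These maps respect the filtration by form degree. On the $E_1$-pages $H^*(Y_\pm,\Omega^*)$, the maps $\phi$ and $\phi^t$ are the actions of the correspondences $\Gamma$ and $\Gamma^t$. The action of properly supported Chow correspondences on Hodge cohomology respects composition \cite{CR}. By the dimension hypothesis, an element of $\mr{CH}_n(Y_+\times_BY_+)$ is determined by its restriction over $B^\circ$. So $\Gamma^t\circ\Gamma$ is the diagonal, and $\phi^t\phi$ is the identity on the $E_1$-page.

Hence $\phi^t\phi$ is unipotent on $H_+$, and likewise $\phi\phi^t$ is unipotent on $H_-$. The binomial series defines a self-adjoint operator $(\phi^t\phi)^{-1/2}$, and $\phi\circ(\phi^t\phi)^{-1/2}$ is the required isometry.
\end{proof}

\section{Virtual Classes and Wall-Crossing}

\subsection{Virtual Classes of d-Critical Spaces}

A \emph{d-critical structure} on a space or stack $S$ over $k$ is a section $s$ of Joyce's sheaf $\mc S^0_S$ which is d-critical over $\bar k$ \cite{Jo}. A \emph{chart} $(Y,f)$ presents $S$ locally as $\mr{Crit}(f)$ in a smooth $Y$, with $s=f$ modulo the square of the ideal $I$ of $S$. If an embedding $S\subseteq Y$ satisfies $T_xS=T_xY$, then every lift $f$ of $s$ gives a chart near $x$ \cite[Proposition 2.7]{Jo}. In particular, charts exist over $k$.

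\begin{defn}
Let $\mc I$ be a line bundle on a d-critical space $S$. An \emph{$\mc I$-orientation} $\theta$ assigns a square class $\theta(x)$ in $\mc I_x$ to each point $x$. We require that Nisnevich locally there be a chart $(Y,f)$ and a generator $\sigma$ of $\mc I$ with $\sigma(x)=\theta(x)\disc_xf$ for all $x$.
\end{defn}

\begin{pr}\label{glue}
The cycles $\langle\sigma\rangle\Phi_f\ell(Y)$ glue to a cycle $\ell(S,\theta)\in\Lag(S,\mc I)$. This cycle is multiplicative under products of oriented d-critical spaces.
\end{pr}

\begin{proof}
Replacing $(Y,f)$ by $(Y\times\mb A^1,f+y^2/2)$ changes neither $\disc_xf$ nor the cycle in $\Lag(S)$, because $\Phi_{y^2/2}\ell(\mb A^1)$ is the pushforward of $1$ from the origin.

Let $(Y,f)$ and $(Y',f')$ be two charts. Choose \'etale coordinates $y'$ on $Y'$, and lift their restrictions to $S$ to functions $\varphi$ on $Y$. Then $(y,y'-\varphi(y))$ is an \'etale map $Y\times Y'\to Y\times\mb A^{\dim Y'}$ which sends $S$ isomorphically to $S\times0$. The same holds with $Y$ and $Y'$ exchanged. So we may assume that $Y=Y'$ and $f'-f\in I^2$.

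Write $f'=f+\sum g_{ij}\,\partial_if\,\partial_jf$ with $g$ symmetric, and let $H,H'$ be the Hessians. Then $df'=u\cdot df$ for a matrix $u$ which equals $1+2Hg$ on $S$. Thus $u$ induces the identity of $\Omega_S=\operatorname{coker}H$, and $uH=H'$ on $S$. At a point $x$, the symmetric matrices $H$ and $H'$ have the same kernel $T_xS$, and hence the same image. So $u(x)$ is invertible, and its determinant is $\disc_xf'/\disc_xf$.

Since $\xi+df'/t=u(u^{-1}\xi+df/t)$, we get
\[ \Phi_{f'}\ell(Y)=\langle\det u\rangle\,(u^{-1})^*\Phi_f\ell(Y). \]
An automorphism of $\Omega_Y|_S$ over $\Omega_S$ acts trivially on $\Th_\Lambda$, so we may omit $(u^{-1})^*$. The two local cycles therefore have the same multiplicities, and they glue by Lemma \ref{lag}. Multiplicativity follows from that of $\Phi$.
\end{proof}

We put $[S]^{vir}=0^*\ell(S,\theta)\in\CH_0(S,\mc I)$.

For a d-critical stack $\mc X$, Joyce's canonical bundle $K_{\mc X}$ on $\mc X_{red}$ is identified with $K_{\mc Y}^{\otimes2}$ in each chart $(\mc Y,f)$. The square class $\kappa(x)=\disc_x(f)\,e^{\otimes2}$, where $e$ generates $K_{\mc Y}|_x$, does not depend on the chart. A \emph{strong} $\mc I$-orientation is the image $\theta$ of $\kappa$ under an isomorphism $K_{\mc X}\simeq\mc I\otimes\mc N^{\otimes2}$. Strong orientations pull back along smooth maps.

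\begin{rmk}
Let $S$ be the quasi-projective truncation of a $(-1)$-shifted symplectic derived scheme, with a strong orientation. Then $[S]^{vir}$ is the virtual class of \cite{LeCone}.

To see this, present the tangent complex as $E_0\to E_1$, so that $E_1$ surjects onto the obstruction sheaf $\Omega_S$. Levine's class is the pullback to the zero section of a cycle on the Behrend--Fantechi cone in $E_1$. This cycle is a Lagrangian cycle, and it depends only on the obstruction theory and on the identification of the obstruction sheaf with $\Omega_S$.

Over $\bar k$, these data are locally those of a chart, by the Darboux theorem \cite{BBBJ}. Compatibility with them is an affine-linear condition on a morphism of complexes, and it forces the morphism to be invertible. So the same holds over $k$. In a chart, the cycle of the cone is $\Phi_f\ell(Y)$, up to the antipodal map according to sign conventions. The antipodal map does not affect $0^*$.
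\end{rmk}

\subsection{The Wall-Crossing Formula}

\begin{defn}\label{wall}
A \emph{wall} is a d-critical stack $\mc X$ with a good moduli space $M$ and two perfect complexes $\mc A,\mc B$, satisfying the following condition. At each geometric point $x$ which is closed in its fibre over $M$, the stabiliser is $G_x=\prod_iGL(V_i)$ and, up to summands with trivial action,
\[ T_x\mc X=\bigoplus_{i,j}\mr{Hom}(V_i,V_j)^{e_{ij}}\oplus\bigoplus_iV_i^{a_i}\oplus\bigoplus_i(V_i^\vee)^{b_i},\qquad \mc A_x=\bigoplus_iV_i^{c_i},\qquad\mc B_x=\bigoplus_iV_i^{c'_i}, \]
where $e_{ij}=e_{ji}$, $\ c_i,c_i'>0$, and $a_i+c_i=b_i+c'_i$.
\end{defn}

Let $\mc G\subseteq\mr{Map}(B\mb G_m,\mc X)$ be the union of the components on which $\mc A$ has only the weights $0$ and $1$. By Luna's theorems, $\mc G$ has a good moduli space which is finite over $M$, and the map $\mc G\to\mc X$ preserves closed points. So the weight one parts $\mc A_1,\mc B_1$ are vector bundles on $\mc G$. Denote their ranks by $r$ and $r'$. Let
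\[ Z_+\subseteq\Tot(\mc A_1),\qquad Z_-\subseteq\Tot(\mc B_1^\vee) \]
be the semistable loci over $M$ for $\det\mc A$ and $(\det\mc A)^{-1}$ respectively. For a point $x$ of $\mc G$, let $\nu(x)$ be the dimension of the weight $-1$ part of $T_x\mc X\oplus\mr{Lie}\,G_x$.

\begin{thm}[Wall-Crossing Formula]\label{wcf}
Let $\mc X$ be a wall, $\mc I$ a line bundle on $M$, and $\theta$ a strong $\mc I$-orientation of $\mc X$. Then $Z_\pm$ are spaces, and the maps $\pi_\pm:Z_\pm\to M$ are proper. The pullback of $s$ is a d-critical structure on $Z_\pm$, with $\mc I$-orientation $\theta'=(-1)^\nu\theta$. In $\Lag(M,\mc I)$ we have
\[ \pi_{+*}\Big((-1)^{r'}\delta^r\,\ell(Z_+,\theta')\Big)=\pi_{-*}\Big((-1)^{r}\delta^r\,\ell(Z_-,\theta')\Big). \]
\end{thm}

\begin{proof}
Fix a point $m$ of $M$, not necessarily closed. By Lemma \ref{lag} we may pass to Nisnevich neighbourhoods of $m$ as often as we like.

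\medskip\noindent\emph{Step 1: a smooth model.}
By \cite[Theorem 6.1]{AHR}, the stack $\mc X$ is Nisnevich locally on $M$ the quotient of an affine scheme by some $GL_N$. Embed it in $[U/GL_N]$, where $U$ is a representation, and let $I$ be its ideal. Let $\Gamma$ be the residual gerbe of the closed point in the fibre over $m$.

Every vector bundle on $\Gamma$ is a summand of the restriction of a representation. Lifting idempotents, we can extend it to $[U/GL_N]$ over a Nisnevich neighbourhood of $m$. Maps out of vector bundles lift as well, since taking invariants is exact.

Apply this to the image $E$ of $d:I\to\Omega_U|_\Gamma$. We obtain an extension of $E$ with a map $E\to I$ which splits $d$ over $\Gamma$. After shrinking, the zero locus $\mc Y$ of this map is smooth of pure dimension. It contains $\mc X$ and has the same tangent spaces as $\mc X$ along $\Gamma$.

Lift $s$ to an invariant function $f$. After shrinking again, $\mc X=\mr{Crit}(f)$. Embed the good moduli space $M_0$ of $\mc Y$ in an affine space $A$, and extend $f$ to $A$.

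Extend the non-trivial parts of $\mc A|_\Gamma$ and $\mc B|_\Gamma$ to vector bundles on $\mc Y$. By lifting isomorphisms from closed points, we see that near $m$ they have the same determinants on $\mc X$, and the same weight one parts on $\mc G$, as $\mc A$ and $\mc B$. From now on $\mc A,\mc B$ denote these bundles.

By Luna's slice theorem, after extending scalars, $(\mc Y,\mc A,\mc B)$ is \'etale locally on $M_0$ isomorphic to $[T_x\mc X/G_x]$ with the bundles $\bigoplus V_i^{c_i}$ and $\bigoplus V_i^{c_i'}$. We call this the \emph{linear model}. We use it only to check geometric properties, so the gerbe $\Gamma$ need not be neutral.

\medskip\noindent\emph{Step 2: two small resolutions.}
Put $\mc W=\Tot_{\mc Y}(\mc A\oplus\mc B^\vee)$, and let $B$ be its good moduli space. Let $W_\pm\subseteq\mc W$ be the semistable loci for $(\det\mc A)^{\pm1}$.

In the linear model, a point of $\mc W$ consists of a representation of a symmetric quiver on $V=\bigoplus V_i$, together with $a_i+c_i$ vectors in $V_i$ and as many covectors. By \cite{Ki}, it lies in $W_+$ exactly when the vectors generate $V$. It lies in $W_-$ exactly when the covectors vanish on no non-zero subrepresentation. Such points have trivial stabiliser. Hence $W_\pm$ are smooth schemes, projective over $B$.

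We claim that they satisfy the hypotheses of Proposition \ref{small}. Let $B^\circ$ be the locus where the closed point of the fibre of $\mc W$ has trivial stabiliser. At any other closed point, the stabiliser $G$ is a product of general linear groups of positive rank. Write the slice representation as $T^G\oplus N$. The representation $N$ is self-dual, because the linear model of $\mc W$ is self-dual.

The null cone of $N$ is a finite union of sets $G\cdot N^{>0}$, where $N^{>0}$ is the positive part for a generic cocharacter of a maximal torus. This subspace is stable under a Borel subgroup and has dimension at most $\frac12\dim N$. The fibres of $W_\pm$ are open in the quotient stack of the null cone by $G$, so their dimension is at most
\[ \tfrac12(\dim N-\dim G-\rk G). \]
The corresponding Luna stratum of $B$ has dimension $\dim T^G$. Over this stratum the fibre products therefore have dimension at most $\dim\mc W-\rk G$. This proves the claim.

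\medskip\noindent\emph{Step 3: compactification.}
The map $B\to M_0$ need not be proper. Let $\mb T=\mb G_m^2$ scale $\mc A$ and $\mc B^\vee$. In the linear model, the invariants are generated by traces of cycles and by values of a covector on the image of a vector along a path \cite{LP}. Hence $\mc O(B)$ is generated over $\mc O(M_0)$ in bidegrees $(1,0)$, $(0,1)$ and $(1,1)$.

Let $\mb T$ act on $\mb A^2$ in the standard way. For $J\subseteq\{1,2\}$, let $U_J\subseteq B\times\mb A^J$ be the semistable locus for the character $(2,1)$. Any two of the three bidegrees form a basis of $\mb Z^2$, and none of them is proportional to $(2,1)$. So $\mb T$ acts freely on $U_J$, and $U_J/\mb T$ is projective over $M_0$.

The varieties $W_{\pm,J}=(W_\pm\times_BU_J)/\mb T$ are smooth, and Proposition \ref{small} applies to them over $U_J/\mb T$. By inclusion and exclusion, $[W_\pm]=\sum_J(-1)^{|J|}[W_{\pm,J}]$ in $K_0(\mr{Var}/A)$. Therefore
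\begin{equation}\label{flop}
\mr{cc}[W_+]=\mr{cc}[W_-]\quad\text{in }\Lag(A).
\end{equation}

\medskip\noindent\emph{Step 4: fixed loci.}
The diagonal $\mb G_m\subseteq\mb T$ contracts $B$ to $M_0$, so every orbit in $W_\pm$ has a limit at $0$. At a fixed point, the scaling is realised by a grading of $V$.

On $W_+$ the old vectors have weight $0$ and the new ones have weight $1$. Since they generate $V$, only these two weights occur, and the component in $\mc B^\vee$ is zero. So the fixed locus $F_+$ is obtained from $\mc Y$ in the same way as $Z_+$ is obtained from $\mc X$. Dually, after inverting the grading, the fixed locus $F_-\subseteq W_-$ is the analogue of $Z_-$.

Let $t_{\pm}$ be the virtual ranks of the weight $\pm1$ parts of the tangent complex of $\mc Y$. These are locally constant functions, and Definition \ref{wall} gives $t_+-t_-=r'-r$. Put $\rho=\rk\mc A+\rk\mc B$. Counting tangent weights gives the following table.
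\[
\begin{array}{c|c|c}
 &\text{dimension}&\text{rank of the attracting bundle}\\ \hline
F_+&\dim\mc Y-t_+-t_-+r&t_-+\rho-r\\
F_-&\dim\mc Y-t_+-t_-+r'&t_++\rho-r'=t_-+\rho-r
\end{array}
\]
The attracting sets are Zariski locally trivial affine bundles, over any field \cite{He}. Apply Proposition \ref{cc} to \eqref{flop} and cancel $(-1)^{\dim\mc Y}\delta^\rho$. We get
\begin{equation}\label{smoothwcf}
\pi_{+*}\big((-1)^{r'}\delta^{r+t_-}\ell(F_+)\big)=\pi_{-*}\big((-1)^{r}\delta^{r+t_-}\ell(F_-)\big).
\end{equation}

\medskip\noindent\emph{Step 5: the potential and the orientation.}
The schemes $F_\pm$ are smooth over $\mr{Map}(B\mb G_m,\mc Y)$, and $df$ has weight zero. Hence $\mr{Crit}(f|_{F_\pm})=F_\pm\times_{\mc Y}\mc X=Z_\pm$. So $Z_\pm$ is proper over $M$ and d-critical, with chart $(F_\pm,f)$.

Trivialise $\mc I$. On $\mc X_{red}$ the square of $\mc N\otimes K_{\mc Y}^{-1}$ is then trivial. The stabilisers of closed points are connected, so they act trivially on this line bundle, and it descends to $M_{red}$ \cite[Theorem 10.3]{Al}. After shrinking, there is thus a unit $\sigma$ on $M$ with $\sigma(x)=\theta(x)\disc_xf$ at every point of $\mc X$.

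At a point $x$ of $Z_\pm$, the Hessian of $f$ pairs the weight $1$ part with the weight $-1$ part. The rank of this pairing is congruent to $t_-+\nu(x)$ modulo $2$. Each hyperbolic plane has determinant $-1$, so
\[ \theta'(x)\,\disc_x(f|_{F_\pm})=(-1)^{t_-}\sigma(x). \]
Hence $\theta'$ is an orientation, and $\ell(Z_\pm,\theta')=\langle\sigma\rangle\delta^{t_-}\Phi_f\ell(F_\pm)$. The theorem follows by applying $\Phi_f$ to \eqref{smoothwcf}, using \eqref{phipush}, and multiplying by $\langle\sigma\rangle$.
\end{proof}

\section{Orientations for Curves on Calabi--Yau Threefolds}

From now on $X$ is a Calabi--Yau threefold.

\subsection{The Incidence Line Bundle}

Let $S$ be smooth, and let $\pi:X_S\to S$ be the projection. Consider points $\Psi$ of the $K$-theory spaces with support $K_Z(X_S)$, where the fibres of $Z\to S$ have dimension at most one. Such a point has a codimension two cycle $z(\Psi)$. For virtual perfect complexes $U,U'$ we put
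\[ D(U,U')=\det\big(\RHom_\pi(U,U')[1]\big), \]
a graded line bundle on $S$. For $\Psi,\Psi'$ as above it has degree zero. The next lemma is a form of Bloch's biextension \cite{Bl}.

\begin{lemma}\label{incidence}
There is a symmetric biadditive pairing $\langle z,z'\rangle$ from relative $1$-cycles to line bundles on $S$, natural in $S$ and trivialised when the supports are disjoint. There is a unique natural biadditive isomorphism
\[ D(\Psi,\Psi')\simeq\langle z(\Psi),z(\Psi')\rangle \]
which respects the trivialisations for disjoint supports. The symmetry acts trivially on $\langle z,z\rangle$.
\end{lemma}

\begin{proof}
We use the slice tower of $\mr{KGL}$ \cite{LeTower}. The space $X_S/(X_S\setminus Z)$ is $2$-effective, so $K_Z(X_S)$ is also the $f_2\mr{KGL}$-cohomology with support in $Z$. Its map to the cohomology of $s_2\mr{KGL}=\mb Z(2)[4]$ is the cycle map, and the target is a discrete space.

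The dual of $X_+$ is $(-3)$-effective. So $R\pi_*$ takes $f_4\mr{KGL}$ to $f_1\mr{KGL}$, and on slices it induces the pushforward from $\mb Z(4)[8]$ to $\mb Z(1)[2]$. The map $\Omega^\infty f_1\mr{KGL}\to\Omega^\infty\mb Z(1)[2]=B\mb G_m$ is the determinant.

Let $\langle z,z'\rangle$ be the line bundle given by $-\pi_*(z\cup z')$. The tower is multiplicative and $z(\Psi^\vee)=z(\Psi)$, so we obtain the isomorphism. It respects the trivialisations because all products have support in $Z\cap Z'$.

Two such isomorphisms differ, over a field $K$, by a biadditive function on $K_0(\mr{Coh}_{\le1}X_K)$ with values in $K^\times$. This function equals $1$ when the supports are disjoint. It is constant in families over $\mb A^1_K$, since units on $\mb A^1_K$ are constant. Apply Chow's moving lemma, first to $1$-cycles and then to $0$-cycles. It shows that such families move any class to one whose support misses a given curve. So the function is identically $1$.

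For a sheaf $F$ over a field, the symmetry of $\langle z(F),z(F)\rangle$ is the determinant of the swap on $R\Gamma(F\otimes^LF)$. This is $(-1)^{\chi(\lambda^2F)}$. Since $c_1(X)=0$, Riemann--Roch gives $\chi(\lambda^2F)=-\frac12\chi(\psi^2F)=-4\chi(F)$, which is even. The sign is additive in $z$, so it is always $1$.
\end{proof}

By uniqueness, the Serre duality isomorphism $D(\Psi,\Psi')\simeq D(\Psi',\Psi)$ and the transposition $D(\Psi,\Psi')\simeq D(\Psi'^\vee,\Psi^\vee)$ both correspond to the symmetry of the pairing. In the same way, $D(\Psi,\Psi')\simeq D(\Psi(1),\Psi'(1))$ corresponds to the identity.

Let $C_d$ be the Chow variety of effective $1$-cycles of degree $d$. The formula $\mc I(z)=\langle z,z\rangle$ defines compatible line bundles on all smooth schemes over $C_d$. This is all we mean by a line bundle on $C_d$. It is enough to define
\[ R_d=\CH_0(C_d,\mc I), \]
because the generators of this group live on closed points and its relations live on smooth projective curves. We have
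\[ \mc I(z+z')\simeq\mc I(z)\otimes\mc I(z')\otimes\langle z,z'\rangle^{\otimes2}. \]
So addition of cycles makes $R=\bigoplus_dR_d$ a commutative algebra over $R_0=\GW(k)$.

\begin{pr}\label{wu}
If $c_2(X)\in2\,\mr{CH}^2(X)$, then $\mc I$ is a square on $C_d$. A choice of square root gives a $\GW(k)$-linear map $\deg:R_d\to\GW(k)$.
\end{pr}

\begin{proof}
Regard $C_d$ as a presheaf on smooth schemes, with universal cycle $z\in H^{4,2}(X\times C_d,\mb Z)$. Then $H^{2,1}(C_d,\mb Z)$ is the group of line bundles in the above sense. We must show that $\pi_*(z^2)$ vanishes modulo $2$.

We have $z^2=Sq^4z$ \cite[Lemma 9.8]{Vo}, and $\pi_*z=0$ because it has negative weight. The Riemann--Roch formula for Steenrod operations, together with $c_1(X)=0$, gives
\[ 0=Sq^4\pi_*z=\pi_*\big(Sq^4z+c_2(X)\,z\big)=\pi_*(z^2).\qedhere \]
\end{proof}

For a quintic threefold the hypothesis holds, since $c_2=10H^2$.

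\subsection{Compatible Orientations}

We first fix signs. Let $C$ be a complex with a symmetric self-duality $C\simeq C^\vee[-1]$, such as a Hessian complex $T\to T^\vee$ in degrees $0,1$. A self-dual triangle $P\to C\to P^\vee[-1]$ identifies $\det C$ with $(\det P)^{\otimes2}$. If $e$ generates $\det P$ and $p=\rk P$, define the square class
\[ \sq(P)=(-1)^{p(p-1)/2}\,e\otimes e\quad\text{in }\det C. \]
The sign makes $\sq$ multiplicative in $P$, for the Koszul sign rule. The isomorphism of determinant functors $\det(P^\vee[-1])\simeq\det P$ can be changed by $(-1)^{\rk P}$. We choose it so that $\sq(P)=1$ when $C$ is $k\xrightarrow{1}k$ and $P=k$. By diagonalising, we then get $\sq(T)=\det H$ for every non-degenerate symmetric $H:T\to T^\vee$.

Over a field, put $\kappa(C)=\sq(\tau_{\le0}C)$.

\begin{lemma}\label{signs}
Let $C=N\oplus N'$ over a field, with $N'=N^\vee[-1]$. Then
\[ \sq(N')=(-1)^{\rk N}\sq(N),\qquad\kappa(C)=(-1)^{\dim H^{\le0}(N')}\sq(N). \]
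\end{lemma}

\begin{proof}
The ratio $\sq(N')/\sq(N)$ is a sign which is multiplicative in exact triangles. So it equals $\varsigma^{\rk N}$ for a fixed sign $\varsigma$. Take $N=[k\xrightarrow1k]$ in degrees $0,1$. Then $C$ is the Hessian complex of a hyperbolic plane $T=N^0\oplus(N^1)^\vee$, and
\[ -1=\sq(T)=\varsigma\sq(N)=\varsigma. \]
The second formula follows from the first, since $\tau_{\le0}C=\tau_{\le0}N\oplus\tau_{\le0}N'$.
\end{proof}

Let $\mathsf A$ be Toda's abelian category \cite{To1}, generated under extensions by $\mc O_X$ and by the objects $F[-1]$ with $\dim F\le1$. We consider objects $E$ of rank zero, and objects of rank one with trivialised determinant. A family of such objects is identified with $\mc O^{\rk E}$ outside a closed subset with fibres of dimension at most one. So it defines a point
\[ \Psi(E)=[E]-\rk(E)[\mc O] \]
of $K$-theory with support. The \emph{cycle} of $E$ is $-z(\Psi(E))$. The \emph{class} of $E$ is $(d,n)$, where $d$ is the degree of its cycle and $n=-\chi(\Psi(E))$.

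The moduli stacks of these objects are truncations of $(-1)$-shifted symplectic stacks \cite{PTVV}, and hence d-critical \cite{BBBJ}. The symplectic form is obtained by integrating, against the Calabi--Yau form, the part of $\mr{ch}_2$ of the universal complex which lies along the moduli directions. So the d-critical structures are additive under direct sums (see also \cite{KPS}), and they are preserved by $E\mapsto E(1)$ and $E\mapsto E^\vee$.

The tangent complex $\mb T$ is $\RHom(E,E)[1]$, or its trace-free part in rank one. By the Darboux theorem of \cite{BBBJ}, on a smooth atlas over $\bar k$ it has the form
\[ \mathfrak g\longrightarrow T_Y\xrightarrow{\ \mr{Hess}f\ }\Omega_Y\longrightarrow\mathfrak g^\vee \]
with its evident self-duality, and $K_{\mc X}^{-1}=(\det P)^{\otimes2}$ for $P=[\mathfrak g\to T_Y]$. Consider the local isomorphisms $K_{\mc X}^{-1}\simeq\det\mb T$ given by the formula for $\sq(P)$. They respect the identification of both fibres with $(\det\tau_{\le0}\mb T_x)^{\otimes2}$. So they glue on the reduced stack and descend to $k$, and they take $\kappa(x)$ to $\kappa(\mb T_x)$.

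Write $\kappa(E)$ for $\kappa(\RHom(E,E)[1])$. Write $\sq(U,U')$ for the square class $\sq(\RHom(U,U')[1])$ in $D(U,U')\otimes D(U',U)$ given by Serre duality. It is multiplicative in both variables. In rank one, with $\Psi=\Psi(E)$, we have
\[ D(E,E)\simeq D(\mc O,\mc O)\otimes D(\mc O,\Psi)\otimes D(\Psi,\mc O)\otimes D(\Psi,\Psi). \]

\begin{defn}
We define a square class in $D(\Psi,\Psi)\simeq\mc I$ by
\[ \theta(E)=\kappa(E)\ \text{ in rank zero},\qquad\theta(E)=\frac{\kappa(E)}{\kappa(\mc O)\,\sq(\mc O,\Psi)}\ \text{ in rank one}. \]
\end{defn}

\begin{pr}\label{theta}
The rule $\theta$ is a strong $\mc I$-orientation. Let $E$ have rank at most one and class $(d,n)$, and let $E'$ have rank zero. Then:
\begin{enumerate}
\item $\theta(E\oplus E')=(-1)^\nu\theta(E)\theta(E')$, where $\nu=\dim\mr{Hom}(E',E)+\dim\mr{Ext}^1(E',E)$;
\item $\theta(E'(1))=\theta(E')$;
\item $\theta(E^\vee)=(-1)^{n\rk E}\,\theta(E)$ whenever $E^\vee$ lies in $\mathsf A$.
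\end{enumerate}
\end{pr}

\begin{proof}
The decomposition of $D(E,E)$ holds in families, and its two middle factors are isomorphic. So $\theta$ is a strong orientation. Lemma \ref{signs} gives
\[ \kappa(E\oplus E')=(-1)^\nu\kappa(E)\,\kappa(E')\,\sq(E,E'). \]
We have $\sq(E,E')=\sq(\mc O,E')^{\rk E}\sq(\Psi,E')$. The first factor cancels in the definition of $\theta(E\oplus E')$. By Lemma \ref{incidence}, the second is the trivial square class of $\langle z,z'\rangle^{\otimes2}$. This proves (1).

Twisting and transposition preserve the Serre pairing, and hence $\kappa$. By Lemma \ref{incidence}, both induce the identity of $\mc I$. This proves (2), and also (3) in rank zero. In rank one, transposition takes $\sq(\mc O,\Psi)$ to $\sq(\Psi^\vee,\mc O)$. By Lemma \ref{signs}, this is $(-1)^n\sq(\mc O,\Psi^\vee)$.
\end{proof}

\section{The DT/PT Correspondence and Rationality}

\subsection{The Walls}

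The slope of a rank zero object of class $(d,n)$ is $n/d\in\mb Q\cup\{\infty\}$. Fix $\mu\in\mb Q\cup\{\infty\}$. A rank one object of $\mathsf A$ is \emph{$\mu$-semistable} if its rank zero subobjects have slope at most $\mu$ and its rank zero quotients have slope at least $\mu$.

Let $\mc X^\mu_\alpha$ be the stack of such objects of class $\alpha$ with trivialised determinant. Let $L^{\mu+}_\alpha$ be the open locus with no rank zero quotient of slope $\mu$, and $L^{\mu-}_\alpha$ the open locus with no rank zero subobject of slope $\mu$. Let $\mc M^\mu_\gamma$ be the stack of objects $F[-1]$ of class $\gamma$, where $F$ is zero or semistable of slope $\mu$.

We use the following results of Toda \cite{To1,To2}, \cite[\S5]{To3}, \cite[\S9, Appendix B]{To4}. The good moduli spaces come from \cite{AHH}.
\begin{enumerate}
\item[(T1)] The stacks $\mc X^\mu_\alpha$ and $\mc M^\mu_\gamma$ are of finite type, are open in the corresponding stacks of complexes, and have separated good moduli spaces. Their closed points are the direct sums of stable objects. The good moduli space of $\mc M^\mu_\gamma$ is projective.
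\item[(T2)] We have $L^{\infty+}_\alpha=I_\alpha$ and $L^{\infty-}_\alpha=P_\alpha$. For fixed $\alpha=(d,n)$ and finite $\mu$, the stack $\mc X^\mu_\alpha$ changes only at $\mu\in\frac1{d!}\mb Z$. It equals $P_\alpha$ for $\mu\gg0$, and $L_\alpha^{\mu\pm}=\mc X_\alpha^{\mu\pm\varepsilon}$ for small $\varepsilon>0$.
\item[(T3)] For finite $\mu$, derived duality identifies $\mc X^\mu_{d,n}$ with $\mc X^{-\mu}_{d,-n}$, and $\mc M^\mu_{d,n}$ with $\mc M^{-\mu}_{d,-n}$. For fixed $d$, the stack $\mc X^0_{d,n}$ is empty when $|n|\gg0$.
\end{enumerate}
These results are stated over $\mb C$. They hold over $k$, because $X$ is defined over a subfield of $k$ which embeds in $\mb C$, and the existence criteria of \cite{AHH} are insensitive to field extension.

We work with series in the monomials $x^{(d,n)}=Q^dq^n$ with coefficients in $R_d$, modulo $Q^{d_0+1}$ for an arbitrary fixed $d_0$. For $u\in\{-1,\delta,\epsilon\}$ and an additive integer function $v$ on classes, we write $u^v$ for the ring automorphism $x^\gamma\mapsto u^{v(\gamma)}x^\gamma$. We regard $d$ and $n$ as such functions.

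Fix $\mu$. A \emph{framing} is a non-empty finite direct sum of functors
\[ E\mapsto R\Gamma(E(m))[1],\qquad E\mapsto R\Gamma(E(-m))[2],\qquad m\gg0. \]
For $\mu=\infty$ only the first kind is allowed. On the stacks $\mc M^\mu_\gamma$ these functors give vector bundles, of ranks $n+md$ and $-n+md$. So the rank functions of framings generate the group $\mb Zn+\mb Zd$ of functions on classes of slope $\mu$.

For a framing $\mc V$, let
\[ H^+_\gamma(\mc V)\subseteq\Tot_{\mc M_\gamma^\mu}(\mc V),\qquad H^-_\gamma(\mc V)\subseteq\Tot_{\mc M_\gamma^\mu}(\mc V^\vee) \]
be the following open loci. In $H^+$, the vector comes from no proper subobject of slope $\mu$. In $H^-$, the covector vanishes on no non-zero subobject of slope $\mu$.

\begin{lemma}\label{walls}
Let $\mc A,\mc B,\mc V$ be framings with rank functions $c,c',v$. The stacks below are walls under the stated conditions, and $Z_\pm$ is the disjoint union over $\gamma$ of the listed spaces.
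\[
\begin{array}{c|c|c|c}
\text{wall}&\text{condition}&Z_+&Z_-\\ \hline
\mc M^\mu_\alpha&c'=c&H^+_\alpha(\mc A)&H^-_\alpha(\mc B)\\
\Tot_{\mc M^\mu_\alpha}(\mc V)&c'=c+v&H^+_{\alpha-\gamma}(\mc V)\times H^+_\gamma(\mc A)&H^-_\alpha(\mc B)\\
\mc X^\mu_\alpha&c'=c+n&L^{\mu+}_{\alpha-\gamma}\times H^+_\gamma(\mc A)&L^{\mu-}_{\alpha-\gamma}\times H^-_\gamma(\mc B)
\end{array}
\]
Where no $\gamma$ is shown, only $\gamma=\alpha$ occurs. We have $r=c(\gamma)$ and $r'=c'(\gamma)$. The d-critical structure and the orientation $\theta'$ of $Z_\pm$ are the product ones. The good moduli spaces are proper.
\end{lemma}

\begin{proof}
A closed point of $\mc X^\mu_\alpha$ has the form $E_0\oplus\bigoplus V_i\otimes E_i$, with $E_0$ stable of rank one and the $E_i$ distinct, stable, of rank zero and slope $\mu$. Its stabiliser is $\prod GL(V_i)$. We have
\[ e_{ij}=\dim\mr{Ext}^1(E_i,E_j),\qquad a_i=\dim\mr{Ext}^1(E_0,E_i),\qquad b_i=\dim\mr{Ext}^1(E_i,E_0). \]
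Serre duality and Riemann--Roch give $e_{ij}=e_{ji}$ and $a_i-b_i=n(E_i)$. For the first two stacks $E_0$ is absent, and $(a_i,b_i)$ is $(0,0)$ or $(v(E_i),0)$. So all three stacks are walls.

In each case, $\mc G$ is the disjoint union over $\gamma$ of the product of the same stack in class $\alpha-\gamma$ with $\mc M^\mu_\gamma$. The second factor has weight one. The Hilbert--Mumford criterion gives the table. The statement on orientations is Proposition \ref{theta}(1).

The first two stacks have the same projective good moduli space. By Theorem \ref{wcf}, the spaces $H^\pm$ are therefore proper. For the third stack, suppose that all the $L^{\mu+}_{\alpha-\gamma}$ are proper, and choose $\mc A$ with $c_i\ge\dim V_i$ at every closed point. Then $Z_+$ is proper and surjects onto the good moduli space. So that space is proper, and hence so is $L^{\mu-}_\alpha$. This settles the case $\mu=\infty$. The other cases follow from (T2), by induction on $d$ and descending induction on the walls.
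\end{proof}

In each case, Lemma \ref{incidence} shows that stabilisers act trivially on $D(\Psi,\Psi)$. So this line bundle descends to a line bundle $\mc I$ on the good moduli space $M$. Points of $M$ and germs of smooth curves in $M$ lift to the stack after finite extension, and the isomorphism of Lemma \ref{incidence} is natural. Hence taking cycles defines a pushforward $\CH_0(M,\mc I)\to R_d$.

For each of the proper spaces $S$ above, we write $[S]\in R$ for the image of $[S]^{vir}$. Put
\[ \mathsf L^{\mu\pm}=\sum_\alpha[L^{\mu\pm}_\alpha]\,x^\alpha. \]

\begin{pr}\label{cocycle}
There are invertible series $h^\mu_c$, indexed by the functions $c\in\mb Zn+\mb Zd$ on classes of slope $\mu$, such that
\[ h^\mu_v=\sum_\gamma\epsilon^{v(\gamma)}[H^\pm_\gamma(\mc V)]\,x^\gamma \]
for every framing $\mc V$ of rank $v$ and either sign, and
\begin{equation}\label{coc}
h^\mu_{v+c}=h^\mu_v\cdot\delta^v(h^\mu_c).
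\end{equation}
If we put $\mathsf N^\mu=\epsilon^n(h^\mu_n)$, then
\begin{equation}\label{cross}
\mathsf L^{\mu+}=\mathsf L^{\mu-}\cdot\mathsf N^\mu.
\end{equation}
\end{pr}

\begin{proof}
Apply Theorem \ref{wcf} to the walls of Lemma \ref{walls}, then apply $0^*$ and push forward to $R$. The coefficients in that theorem can be written as $(-1)^{r'-r}\epsilon^r$ and $\epsilon^{r'-r}\epsilon^{r'}$.

The first wall shows that the displayed sum depends only on $v$, and not on $\mc V$ or on the sign. The second wall gives
\[ \epsilon^v(h_v)\cdot(-1)^v(h_c)=\epsilon^v(h_{v+c}). \]
Applying $\epsilon^v$, we get \eqref{coc} for rank functions of framings. This says that $c\mapsto(h_c,c)$ is a homomorphism from a commutative semigroup to a semidirect product group. So it extends uniquely to the group $\mb Zn+\mb Zd$.

The third wall gives
\[ \mathsf L^{\mu+}\cdot(-1)^n(h_c)=\mathsf L^{\mu-}\cdot\epsilon^n(h_{n+c})=\mathsf L^{\mu-}\cdot\mathsf N^\mu\cdot(-1)^n(h_c). \]
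Cancelling the invertible factor, we get \eqref{cross}.
\end{proof}

\subsection{The DT/PT Correspondence}

\begin{thm}[Quadratic DT/PT Correspondence]\label{dtpt}
For every $d$ we have $\DT_d(q)=\DT_0(q)\cdot\PT_d(q)$ in $R_d((q))$.
\end{thm}

\begin{proof}
For $\mu=\infty$, the series $\mathsf N^\infty$ lies in $\GW(k)[[q]]$. By (T2), equation \eqref{cross} reads $\DT_d=\PT_d\cdot\mathsf N^\infty$. Since $\PT_0=1$, the case $d=0$ gives $\mathsf N^\infty=\DT_0$.
\end{proof}

\subsection{Rationality and the Functional Equation}

Let $\mathsf S$ be the ring of sums $\sum_{d\le d_0}s_dQ^d$ with
\[ s_d\in R_d\otimes\mb Z\big[q^{\pm1},\ (1-q^{2e})^{-1}:1\le e\le d_0\big]. \]
Its elements are determined by their expansions in $q$, and also by their expansions in $q^{-1}$. The ring $\mathsf S$ has an automorphism $T:Q\mapsto qQ$ and an involution $\iota:q\mapsto\delta q^{-1}$.

\begin{lemma}\label{products}
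Let $a,b\in\mathsf S$ have Laurent polynomial coefficients and be congruent to $1$ modulo $Q$. Then the products
\[ \Pi_+(a,b)=\prod_{j\ge0}T^{2j}(ab^j),\qquad\Pi_-(a,b)=\prod_{j<0}T^{2j}(ab^j) \]
are the expansions of elements of $\mathsf S$, in $q$ and in $q^{-1}$ respectively. These two elements are inverse to each other.
\end{lemma}

\begin{proof}
We have $b^j=\sum_{i\le d_0}\binom ji(b-1)^i$. So each coefficient of $\Pi_+$ is a combination, with Laurent polynomial coefficients, of finitely many sums
\[ \sum_{0\le j_1<\dots<j_s}p(j_1,\dots,j_s)\,q^{2(d_1j_1+\dots+d_sj_s)}. \]
Here $p$ is an integer-valued polynomial, $d_i\ge1$ and $\sum d_i\le d_0$. Expand $p$ in binomial coefficients of $j_1$ and of the differences $j_{i+1}-j_i-1$, and sum. This shows that $\Pi_+\in\mathsf S$. The same argument applies to $\Pi_-$.

Put $\Pi=\Pi_+\Pi_-$. Shifting the index $j$ gives
\[ \Pi(a,b)=T^2\Pi(ab,b)=T^2\big(\Pi(a,b)\,\Pi(b,1)\big). \]
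An element of $\mathsf S$ fixed by $T^2$ has no terms of positive degree $e$, because $1-q^{2e}$ is invertible. Taking $b=1$, we get $\Pi(a,1)=1$ for all $a$. Then $\Pi(a,b)$ is also fixed by $T^2$, so it equals $1$.
\end{proof}

\begin{thm}[Rationality]\label{rational}
We have the product formula
\[ \sum_d\PT_d(q)\,Q^d=\mathsf L^{0+}\cdot\prod_{0<\mu<\infty}\mathsf N^\mu, \]
where the coefficients of $\mathsf L^{0+}$ are $\iota$-invariant Laurent polynomials. Each $\PT_d(q)$ is the expansion of a rational function whose denominator is a product of polynomials $1-q^{2e}$ with $1\le e\le d$, and
\[ \PT_d(\delta q^{-1})=\PT_d(q). \]
\end{thm}

\begin{proof}
The product formula follows from \eqref{cross} and (T2), by crossing the positive walls one at a time.

The function $n$ vanishes on classes of slope $0$. So $\mathsf N^0=1$ and $\mathsf L^{0+}=\mathsf L^{0-}$. By (T3) and Proposition \ref{theta}(3), we have $[L^{0-}_{d,-n}]=\delta^n[L^{0+}_{d,n}]$, and these classes vanish for $|n|\gg0$. This proves the claim about $\mathsf L^{0+}$.

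Twisting by $\mc O_X(2j)$ identifies $\mc M^\mu_{d,n}$ with $\mc M^{\mu+2j}_{d,n+2jd}$. It takes framings to framings and preserves $\theta$, by Proposition \ref{theta}(2). Hence $h^{\mu+2j}_n=T^{2j}h^\mu_{n+2jd}$. The automorphism $\delta^{2d}$ is the identity, so \eqref{coc} gives
\[ \mathsf N^{\mu+2j}=T^{2j}\big(\mathsf N^\mu\,b_\mu^j\big),\qquad b_\mu=\epsilon^n(h^\mu_{2d}),\quad j\in\mb Z. \]
Only finitely many slopes $\mu\in[0,2)$ occur in degree at most $d_0$. By Lemma \ref{products}, the products $\prod_{\mu>0}\mathsf N^\mu$ and $\prod_{\mu<0}\mathsf N^\mu$ over finite slopes are therefore mutually inverse elements of $\mathsf S$. Taking $d_0=d$, we obtain rationality with the stated denominator.

If $\mc V$ is a framing, then so is $\mc V'(E)=\mc V(E^\vee)^\vee$, by Serre duality. Derived duality identifies $H^+(\mc V)$ in slope $\mu$ with $H^-(\mc V')$ in slope $-\mu$, and it preserves $\theta$ in rank zero. Hence $h^\mu_n(q^{-1})=h^{-\mu}_{-n}(q)$. By \eqref{coc},
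\[ \iota(h^\mu_n)=\delta^n(h^{-\mu}_{-n})=(h^{-\mu}_n)^{-1}. \]
It follows that $\iota(\mathsf N^\mu)=(\mathsf N^{-\mu})^{-1}$, and so
\[ \iota\Big(\prod_{\mu>0}\mathsf N^\mu\Big)=\Big(\prod_{\mu<0}\mathsf N^\mu\Big)^{-1}=\prod_{\mu>0}\mathsf N^\mu. \]
Both factors in the product formula are thus $\iota$-invariant.
\end{proof}

\begin{exa}\label{line}
Let $C\subseteq X$ be a line over $k$ with normal bundle $\mc O(-1)^{\oplus2}$. It is an isolated point of $C_1$. Over this point the stacks $\mc M^n_{1,n}$ equal $B\mb G_m$, and by Proposition \ref{theta}(2) they all have the same orientation $\theta$. The spaces $H^+$ are projective spaces. The contribution of $C$ to $\PT_1$ is therefore
\[ \langle\theta\rangle\sum_{n\ge1}(-1)^{n-1}(1+\delta+\dots+\delta^{n-1})\,q^n=\frac{\langle\theta\rangle\,q}{(1+q)(1+\delta q)}. \]
Its Witt class is $\langle\theta\rangle q/(1-q^2)$, which changes sign under $q\mapsto q^{-1}$.
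\end{exa}

\begin{co}[Grothendieck--Witt and Witt Valued Invariants]\label{witt}
Suppose that $c_2(X)\in2\,\mr{CH}^2(X)$, and fix a square root of $\mc I$ on $C_d$. Let $\beta$ be a curve class of degree $d$, or any open and closed subset of $C_d$. Let $\DT_\beta,\PT_\beta\in\GW(k)((q))$ be the degrees of the parts of $\DT_d,\PT_d$ lying over $\beta$. Then $\PT_\beta$ is rational, and
\[ \DT_\beta(q)=\DT_0(q)\cdot\PT_\beta(q),\qquad\PT_\beta\big(\langle-1\rangle q^{-1}\big)=\PT_\beta(q). \]
In particular, the image of $\PT_\beta$ in $W(k)((q))$, and its signature for every ordering of $k$, are rational functions invariant under $q\mapsto-q^{-1}$.
\end{co}

\begin{proof}
Project the identities of Theorems \ref{dtpt} and \ref{rational} to the summand of $R_d$ given by $\beta$, and apply the $\GW(k)$-linear map of Proposition \ref{wu}.
\end{proof}

\end{document}
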